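\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Rel}{\mathbf{Rel}}
\newcommand{\FdOS}{\mathbf{FdOS}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\ssl}{\mathfrak{sl}}
\newcommand{\proj}[1]{|#1\rangle\langle #1|}

\title{Quantum round elimination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a quantum network of maximum degree $\Delta$ that is not allowed to err needs $\Theta(\Delta)$ rounds of communication to compute a maximal matching or a maximal independent set. This settles the zero-error case of a problem of Flin, Li and Suomela, for which the known lower bound was $\Omega(\log\Delta/\log\log\Delta)$. The lower bound is obtained by performing round elimination in the dagger compact quantaloid of finite-dimensional operator spaces instead of the category $\Rel$ of sets and relations, with the modular law taking over the role of case distinctions. The same method shows that sinkless orientation needs $\Theta(\log n)$ rounds. For the upper bound, we colour directed cycles with a constant number of colours in one round and without error.
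\end{abstract}

\tableofcontents

\section{Introduction}

In the \emph{LOCAL model} \cite{Linial}, the $n$ vertices of a graph are processors with distinct identifiers. They exchange messages of arbitrary size with their neighbours in synchronous rounds, after which each of them announces its part of the solution of a graph problem. The \emph{quantum-LOCAL model} \cite{GKM} allows the processors and the messages to be quantum systems. We call an algorithm \emph{exact} if it is correct with probability one, so exact algorithms are the quantum counterparts of deterministic ones.

Two basic problems in these models are finding a maximal matching and finding a maximal independent set. On graphs of maximum degree $\Delta$, both can be solved classically in $O(\Delta+\log^*n)$ rounds \cite{PR,BEK}. Balliu, Brandt, Hirvonen, Olivetti, Rabie and Suomela \cite{BBHORS} proved that deterministic algorithms need $\Omega(\min\{\Delta,\log n/\log\log n\})$ rounds, and Brandt and Olivetti \cite{BO} sharpened the dependence on $\Delta$.

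Recently, Flin, Li and Suomela \cite{FLS} discovered that quantum algorithms can remove the term $\log^*n$, with high probability. They ask whether the other term can be improved as well: can a maximal matching or a maximal independent set be found in $o(\Delta)$ quantum rounds \cite[Problem 2]{FLS}? The only lower bound they record is $\Omega(\log\Delta/\log\log\Delta)$ \cite{KMW,LP}, and we know of no better one for exact algorithms.

The existing methods stop well short of this problem. Many quantum lower bounds are proved in the stronger online-LOCAL model \cite{Akbari,BG}, in which both problems are solved greedily with constant locality. Arguments specific to quantum mechanics have been found for colouring cycles, either in one round \cite{GL} or without identifiers \cite{CR}. The classical bound rests on \emph{round elimination} \cite{LLL,Brandt}, in which a vertex forgets part of what it knows and goes through all the ways of restoring it. This requires copying information. The obstacle is real, since some lower bounds proved by round elimination are false for quantum algorithms, including exact ones \cite{GHZ}.

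Our approach comes from the work of Jen\v{c}a and Lindenhovius on monoidal quantaloids \cite{JL}. Their idea is that many arguments about relations never use the diagonal maps of sets. They only use that $\Rel$ is dagger compact, and that composition and the monoidal product preserve suprema. Such arguments remain valid for quantum relations, whose homsets are modular lattices instead of Boolean algebras. We apply this idea to round elimination. We replace each processor by an effect in the quantaloid $\FdOS$ of operator spaces, which only records which combinations of message histories are possible. A round is then eliminated by composing with the largest effect. What is left of the classical proof for matchings is a case distinction, and a single use of the modular law turns out to replace it.

In this way we prove that an exact algorithm for maximal matching needs at least $\Delta-1$ rounds once $n\geq 8\Delta^{2\Delta+2}$, even on forests with a given $2$-colouring. For arbitrary $n$, we obtain the full deterministic bound $\Omega(\min\{\Delta,\log n/\log\log n\})$, both for matchings and for independent sets. The size of the messages is not restricted. We also obtain the optimal bound $\Omega(\log n)$ for exact algorithms for sinkless orientation, where the best published bound that we know is $2^{\Omega(\log^*n)}$ \cite{BG}.

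One may wonder whether exact algorithms are simply too weak to be interesting. Indeed, they cannot colour cycles quickly in anonymous networks \cite{CR}, and the algorithm of \cite{FLS} only becomes exact in a limit with infinitely many qubits. We show that with identifiers, finitely many qubits suffice. Hence exact algorithms also remove the term $\log^*n$, and our lower bound is tight. We stress that we do not settle the problem of \cite{FLS} for algorithms that are only correct with high probability.

Section \ref{sec:prelim} recalls what we need about $\FdOS$ and fixes the model. In Section \ref{sec:protocols}, we translate algorithms into effects. Section \ref{sec:elimination} contains the elimination theorem, from which we derive the lower bounds in Section \ref{sec:lower}. The exact colouring algorithm and the upper bounds are in Section \ref{sec:upper}.

\section{Preliminaries}\label{sec:prelim}

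All Hilbert spaces in this article are finite-dimensional, and we identify $X^{**}$ with $X$.

\subsection{The quantaloid of operator spaces}

The objects of $\FdOS$ are nonzero Hilbert spaces, and a morphism $X\to Y$ is a subspace of the space of linear maps $X\to Y$. Composites and monoidal products are the spans of the composites and of the tensor products of the elements. Homsets are ordered by inclusion, with least element $\bot$ and greatest element $\top$. As shown in \cite{JL}, $\FdOS$ is a dagger compact quantaloid. In particular, $\circ$ and $\otimes$ preserve suprema in each argument. Its homsets satisfy the \emph{modular law}:
\begin{equation}\label{eq:modular}
P\leq N\quad\text{implies}\quad N\wedge(M\vee P)=P\vee(M\wedge N).
\end{equation}
A \emph{state} of $X$ is a morphism $\CC\to X$, that is, a subspace of $X$. An \emph{effect} on $X$ is a morphism $X\to\CC$, that is, a subspace of $X^*$.

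\begin{definition}
Let $A$ be a finite set, let $\Theta$ be an effect on $\bigotimes_{e\in A}X_e$, and let $K_e$ be a state of $X_e$ for each $e\in A$. We say that $\Theta$ \emph{vanishes on} $(K_e)_{e\in A}$ if $\Theta\circ\bigotimes_{e}K_e=\bot$.
\end{definition}

Since $\circ$ and $\otimes$ preserve suprema, $\Theta$ vanishes on $(\bigvee_iK_{e,i})_{e}$ if and only if it vanishes on $(K_{e,i(e)})_e$ for every choice of indices $i(e)$. We refer to this as \emph{expanding} the suprema.

If we insert all states except the one indexed by $e$, compactness turns the result into a state of $X_e^*$, which we denote by $\Theta[K_f]_{f\neq e}$. It is spanned by the functionals $x\mapsto\theta(x\otimes\bigotimes_{f\neq e}k_f)$ with $\theta\in\Theta$ and $k_f\in K_f$. Hence $\Theta$ vanishes on $(K_f)_{f\in A}$ if and only if $\Theta[K_f]_{f\neq e}$ annihilates $K_e$.

For a state $K$ of $X\otimes C$, we write
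\[K^\dn:=(\id_X\otimes\top)\circ K\]
for the state of $X$ obtained by discarding $C$. It is the least subspace $K'$ such that $K\leq K'\otimes C$. The map $K\mapsto K^\dn$ preserves suprema.

\subsection{Annihilators}

Fix subspaces $R\leq X$ and $R'\leq X^*$. For $K\leq R$, let $K^\circ$ consist of the elements of $R'$ that annihilate $K$. For $K'\leq R'$, define $(K')^\circ\leq R$ in the same way. We call $Z:=(R')^\circ$ the \emph{null space} of $R$.

\begin{lemma}\label{lem:ann}
For $K,K_1,K_2\leq R$ we have $(K_1\vee K_2)^\circ=K_1^\circ\wedge K_2^\circ$ and $K^{\circ\circ}=K\vee Z$. The same holds with $R$ and $R'$ interchanged.
\end{lemma}
\begin{proof}
The first identity is clear. Write $(-)^\perp$ for annihilators in the full dual space. By finite-dimensionality and (\ref{eq:modular}),
\[K^{\circ\circ}=R\wedge(R'\wedge K^\perp)^\perp=R\wedge(R'^\perp\vee K)=K\vee(R\wedge R'^\perp)=K\vee Z.\qedhere\]
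\end{proof}

\subsection{Exact algorithms}

Initially, a vertex knows $n$, $\Delta$, its degree, and its identifier in $\{1,\ldots,n\}$. Its edges are numbered by \emph{ports}, and it shares no entanglement with other vertices. In each round, every vertex applies a quantum operation and sends a register along each of its edges. After the last round, it obtains its output by a measurement. The registers are finite-dimensional, but their dimensions may depend on $n$, $\Delta$ and the identifiers in any way.

We will use graphs without short cycles. By \cite{ES}, for $d,g\geq3$ there is a $d$-regular graph of girth at least $g$ with at most $4d^g$ vertices. Its bipartite double cover yields:

\begin{lemma}\label{lem:girth}
For $d,g\geq 3$ there is a $d$-regular bipartite graph of girth at least $g$ with at most $8d^{g+1}$ vertices and at most $8d^{g+1}$ edges.
\end{lemma}

\section{Protocols and their effects}\label{sec:protocols}

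We fix a finite bipartite graph $G$, whose vertices are called white and black. We write $E(z)$ for the set of edges at a vertex $z$. When an edge at $z$ is understood, $\bar z$ denotes its other endpoint. The inputs of our algorithms will be the \emph{subforests} of $G$, by which we mean the acyclic subgraphs containing all vertices. This device is taken from classical lower bounds in the supported LOCAL model \cite{simple,supported}.

\subsection{Protocols}

It is convenient to let the two colours take turns. Given $L\geq1$, we say that at step $t\in\{1,\ldots,L\}$ the white vertices \emph{send} and the black vertices \emph{receive} if $L-t$ is even, and the other way round if $L-t$ is odd.

\begin{definition}
A \emph{protocol} of length $L$ with a finite set $\Sigma$ of labels consists of message spaces $C_1,\ldots,C_L$, where $C_L=\CC^\Sigma$, and the following data for each vertex $z$ and each $A\subseteq E(z)$:
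\begin{itemize}
\item memory spaces $H^0=\CC,H^1,\ldots,H^L$, where $H^t=H^{t-1}\otimes C_t^{\otimes A}$ if $z$ receives at step $t$;
\item an isometry $U^t:H^{t-1}\to H^t\otimes C_t^{\otimes A}$ for each step $t$ at which $z$ sends;
\item if $z$ is white, a set $O_{z,A}\subseteq\Sigma^A$ of \emph{permitted outputs} and an orthogonal decomposition $H^L=\bigoplus_{c\in O_{z,A}}H_c$, such that the range of $U^L$ lies in $\bigoplus_cH_c\otimes\bigotimes_{e\in A}|c_e\rangle$.
\end{itemize}
\end{definition}

To run a protocol on a subforest $F$, each vertex $z$ uses the data for the set $A$ of its edges in $F$. At the last step, each white vertex records an output $c$ and sends the label $c_e$ along the edge $e$.

\begin{lemma}\label{lem:normal}
Suppose that a quantum algorithm, which may depend on $G$, runs for $T\geq1$ rounds on each subforest of $G$, and lets each white vertex announce a permitted output. Then some protocol of length $T+1$ produces the same distributions of outputs.
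\end{lemma}
\begin{proof}
We dilate all operations to isometries, keeping the environments in the memories. Since only finitely many registers occur, we may embed the messages in common spaces. At step $t\leq T$, the senders transmit their messages of rounds $t-1$ and $t$, omitting round $0$. They can do so because they have already received all messages of the rounds before $t$. The white vertices receive at step $T$, after which they perform their final measurement coherently, keep the outcome, and send its components.
\end{proof}

\subsection{The effect of a vertex}

From now on we fix a protocol. For an edge $e$ at $z$, let $V^0_{z,e}=\CC$ and
\[V^t_{z,e}=\begin{cases}V^{t-1}_{z,e}\otimes C_t,& z\text{ receives at step }t,\\ V^{t-1}_{z,e}\otimes C_t^*,& z\text{ sends at step }t.\end{cases}\]
Then $V^t_{\bar z,e}$ is the dual of $V^t_{z,e}$. By bending the outgoing wires, we regard the first $t$ steps of $z$ as one linear map $\theta^t_{z,A}:\bigotimes_{e\in A}V^t_{z,e}\to H^t$. Explicitly, $\theta^0_{z,A}=\id_\CC$. If $z$ receives at step $t$, then $\theta^t_{z,A}=\theta^{t-1}_{z,A}\otimes\id$. If $z$ sends, then
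\[\theta^t_{z,A}\Big(\bigotimes_e(v_e\otimes\mu_e)\Big)=\Big(\id\otimes\bigotimes_e\mu_e\Big)U^t\,\theta^{t-1}_{z,A}\Big(\bigotimes_ev_e\Big).\]

\begin{definition}
The \emph{effect of $z$ at time $t$} is $\Theta^t_{z,A}:=\top\circ\CC\theta^t_{z,A}$. It consists of the functionals $\varphi\circ\theta^t_{z,A}$ with $\varphi\in(H^t)^*$.
\end{definition}

\begin{lemma}\label{lem:causal}
Let $t\geq1$.
\begin{itemize}
\item[(a)] If $z$ receives at step $t$, then $\Theta^t_{z,A}=\Theta^{t-1}_{z,A}\circ\bigotimes_{e}(\id\otimes\top)$, where $\top$ is the largest effect on $C_t$.
\item[(b)] If $z$ sends at step $t$, then $\Theta^{t-1}_{z,A}=\Theta^t_{z,A}\circ\bigotimes_e(\id\otimes\top)$, where $\top$ is the largest state of $C_t^*$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) holds because product functionals span the dual of a tensor product. In (b), the right-hand side is spanned by the functionals $(\varphi\otimes\bigotimes_e\mu_e)\circ U^t\circ\theta^{t-1}_{z,A}$. Since $U^t$ is injective, the functionals $(\varphi\otimes\bigotimes_e\mu_e)\circ U^t$ span $(H^{t-1})^*$.
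\end{proof}

\subsection{Reachable states}

The correctness of a protocol says nothing about histories that the rest of the network cannot produce. We therefore single out those that it can.

\begin{definition}\label{def:reach}
The \emph{reachable states} $R^t_{z,e}\leq V^t_{z,e}$ are defined by $R^0_{z,e}=\CC$ and
\[R^t_{z,e}=\begin{cases}R^{t-1}_{z,e}\otimes C_t^*,& z\text{ sends at step }t,\\[2pt] \displaystyle\bigvee_{e\in A\subseteq E(\bar z)}\Theta^t_{\bar z,A}[R^t_{\bar z,f}]_{f\neq e},& z\text{ receives at step }t.\end{cases}\]
\end{definition}

\begin{lemma}\label{lem:reach}
Let $e\in A\subseteq E(z)$.
\begin{itemize}
\item[(a)] For each $t$, we have $\Theta^t_{z,A}[R^t_{z,f}]_{f\neq e}\leq R^t_{\bar z,e}$.
\item[(b)] If $z$ receives at step $t$, then $(R^t_{z,e})^\dn\leq R^{t-1}_{z,e}$.
\end{itemize}
\end{lemma}
\begin{proof}
We use induction on $t$. For $t=0$, (a) is trivial. Let $t\geq1$. If $z$ sends at step $t$, then (a) holds by definition. So let $z$ receive. For $e\in B\subseteq E(\bar z)$, Lemma \ref{lem:causal}(b) and the induction hypothesis give
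\[\big(\Theta^t_{\bar z,B}[R^{t-1}_{\bar z,f}\otimes C_t^*]_{f\neq e}\big)^\dn=\Theta^{t-1}_{\bar z,B}[R^{t-1}_{\bar z,f}]_{f\neq e}\leq R^{t-1}_{z,e}.\]
Taking the supremum over $B$ proves (b). By Lemma \ref{lem:causal}(a), part (b) for the edges $f$, and the induction hypothesis,
\[\Theta^t_{z,A}[R^t_{z,f}]_{f\neq e}=\Theta^{t-1}_{z,A}[(R^t_{z,f})^\dn]_{f\neq e}\otimes C_t^*\leq R^{t-1}_{\bar z,e}\otimes C_t^*=R^t_{\bar z,e}.\qedhere\]
\end{proof}

\section{Elimination}\label{sec:elimination}

From now on, annihilators of states on an edge $e$ at time $t$ are taken with respect to the pair $R^t_{z,e}$ and $R^t_{\bar z,e}$. The null space of $R^t_{z,e}$ is denoted by $Z^t_{z,e}$.

\subsection{Removing a step}

\begin{lemma}\label{lem:null}
Let $K_e\leq R^t_{z,e}$ for each $e\in A$. If $\Theta^t_{z,A}$ vanishes on $(K_e)_e$, then it vanishes on $(K_e^{\circ\circ})_e$.
\end{lemma}
\begin{proof}
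By Lemma \ref{lem:ann}, $K_e^{\circ\circ}=K_e\vee Z^t_{z,e}$. Expand these suprema. In a term containing $Z^t_{z,e}$, all other entries are reachable. By Lemma \ref{lem:reach}(a), inserting them yields a subspace of $R^t_{\bar z,e}$, which annihilates $Z^t_{z,e}$. The only remaining term is $(K_e)_e$.
\end{proof}

The next theorem removes the last message from all edges at once. It preserves every vanishing condition at both ends of the edges.

\begin{theorem}\label{thm:elim}
Let $t\geq1$ and $A\subseteq E(z)$.
\begin{itemize}
\item[(a)] Suppose that $z$ receives at step $t$, and let $K_e\leq R^t_{z,e}$. Then $K_e^\dn\leq R^{t-1}_{z,e}$. If $\Theta^t_{z,A}$ vanishes on $(K_e)_e$, then $\Theta^{t-1}_{z,A}$ vanishes on $(K_e^\dn)_e$.
\item[(b)] Suppose that $z$ sends at step $t$, and let $K_e\leq R^t_{\bar z,e}$. If $\Theta^t_{z,A}$ vanishes on $(K_e^\circ)_e$, then $\Theta^{t-1}_{z,A}$ vanishes on $((K_e^\dn)^\circ)_e$.
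\end{itemize}
\end{theorem}
\begin{proof}
Part (a) follows from Lemmas \ref{lem:reach}(b) and \ref{lem:causal}(a). For (b), let $Y_e=(K_e^\dn)^\circ\leq R^{t-1}_{z,e}$. Then $Y_e\otimes C_t^*$ is contained in $R^t_{z,e}$. It also annihilates $K_e$, because $K_e\leq K_e^\dn\otimes C_t$. Hence $Y_e\otimes C_t^*\leq K_e^\circ$, so $\Theta^t_{z,A}$ vanishes on $(Y_e\otimes C_t^*)_e$. By Lemma \ref{lem:causal}(b), $\Theta^{t-1}_{z,A}$ vanishes on $(Y_e)_e$.
\end{proof}

\subsection{The last step}

It remains to turn the correctness of a protocol into vanishing conditions at time $L$. For an edge $e$ with black endpoint $b$ and for $a\in\Sigma$, let
\[K_a(e):=R^L_{b,e}\wedge\big(V^{L-1}_{b,e}\otimes\CC|a\rangle\big).\]

\begin{proposition}\label{prop:last}
Assume that the girth of $G$ exceeds $2L+2$.
\begin{itemize}
\item[(a)] Let $w$ be white, let $A\subseteq E(w)$, and let $Y_e\leq R^L_{w,e}$ for $e\in A$. Suppose that for each $c\in O_{w,A}$ there is an $e\in A$ such that $Y_e\leq K_{c_e}(e)^\circ$. Then $\Theta^L_{w,A}$ vanishes on $(Y_e)_e$.
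\item[(b)] Let $b$ be black, let $A\subseteq E(b)$, and let $c\in\Sigma^A$. Suppose that $b$ receives the labels $c$ with probability zero on every subforest in which its set of edges is $A$. Then $\Theta^L_{b,A}$ vanishes on $(K_{c_e}(e))_e$.
\end{itemize}
\end{proposition}
\begin{proof}
(a) We have $\Theta^L_{w,A}=\bigvee_c\Theta_c$, where $\Theta_c$ consists of the $\varphi\circ\theta^L_{w,A}$ such that $\varphi$ is supported on $H_c$. By the condition on $U^L$ and Lemma \ref{lem:reach}(a), we have $\Theta_c[Y_f]_{f\neq e}\leq K_{c_e}(e)$ for each $e\in A$. For the edge $e$ provided by the hypothesis, this state annihilates $Y_e$. So each $\Theta_c$ vanishes on $(Y_e)_e$.

(b) We unwind Definition \ref{def:reach}, starting from $b$. By multilinearity, $R^L_{b,e}$ is spanned by vectors that arise as follows. Choose a set of edges containing $e$ at the other endpoint of $e$. For each further edge in this set, choose a set containing it at its other endpoint, and continue up to the vertices at distance $L$ from $b$. A vertex at distance $i$ contributes its map $\theta^{L-i+1}$. Apply an arbitrary functional to its memory, and to each message that it sends away from $b$ at step $L-i+1$. Contract all other pairs of dual indices along the chosen edges different from $e$.

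Let $r_e$ be such a vector for each $e\in A$. By the assumption on the girth, $A$ and the chosen edges together form a tree, which we regard as a subforest $F$. Run the protocol on $F$, but stop each vertex at distance $i\geq1$ from $b$ after step $L-i+1$. This is possible, since each operation that is performed only needs messages from operations that are also performed. Let $\Psi$ be the resulting state vector. By construction,
\[\theta^L_{b,A}\Big(\bigotimes_er_e\Big)=(\id\otimes\ell)\Psi\]
for a functional $\ell$ on the registers other than the memory of $b$.

The omitted operations are isometries that do not act on this memory. So if $\pi$ is the projection onto the labels $c$ in the memory of $b$, the hypothesis gives $\pi\Psi=0$. Let $\pi_a$ be the projection of $V^L_{b,e}$ onto $V^{L-1}_{b,e}\otimes\CC|a\rangle$. Then
\[\theta^L_{b,A}\Big(\bigotimes_e\pi_{c_e}r_e\Big)=(\id\otimes\ell)\pi\Psi=0.\]
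Since $K_a(e)\leq\pi_aR^L_{b,e}$, the statement follows.
\end{proof}

\section{Lower bounds}\label{sec:lower}

\subsection{Sound triples}

We encode matchings as in \cite{BBHORS}, with labels $\Sigma=\{\mathsf m,\mathsf o,\mathsf p\}$. A matched white vertex outputs $\mathsf m$ on its matching edge and $\mathsf o$ on its other edges. An unmatched white vertex outputs $\mathsf p$ on all its edges. These are the permitted outputs. They describe a maximal matching if and only if no black vertex receives $\mathsf m$ twice, and no black vertex receives $\mathsf p$ without also receiving $\mathsf m$.

As in the classical proofs \cite{BBHORS,BO}, the second condition is weakened gradually during the elimination.

\begin{definition}
A \emph{triple} $(M,N,P)$ at time $t$ on one of the two colour classes assigns to each edge $e$ three states $M(e),N(e),P(e)\leq R^t_{z,e}$ with $P(e)\leq N(e)$, where $z$ is the endpoint of $e$ in that class. Its \emph{dual} is the triple
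\[\big(N^\circ,\ M^\circ,\ (M\vee P)^\circ\big)\]
on the other class. For $j\geq1$, we call $(M,N,P)$ \emph{$j$-sound} if for each $z$ in its class and each $A\subseteq E(z)$, the effect $\Theta^t_{z,A}$ vanishes on every family $(K_e)_{e\in A}$ of one of the following kinds:
\begin{itemize}
\item[(1)] $K_e=M(e)$ for two of the edges, and $K_e=N(e)$ for the others;
\item[(2)] $K_e=P(e)$ for $j$ of the edges, and $K_e=N(e)$ for the others.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:start}
Assume that the girth of $G$ exceeds $2L+2$, and that the protocol computes a maximal matching of every subforest with probability one. Then the triple
\[(M,N,P)=(K_{\mathsf m},\ K_{\mathsf o}\vee K_{\mathsf p},\ K_{\mathsf p})\]
at time $L$ on the black vertices is $1$-sound, and so is its dual.
\end{lemma}
\begin{proof}
Expand each $N(e)$ in a family of kind (1) or (2). Each resulting term corresponds to labels that a black vertex never receives, so Proposition \ref{prop:last}(b) applies.

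For the dual, we use Proposition \ref{prop:last}(a). A family of kind (1) has the entry $N^\circ$ on two edges. Any permitted output gives one of these edges the label $\mathsf o$ or $\mathsf p$, and $N^\circ$ annihilates $K_{\mathsf o}$ and $K_{\mathsf p}$. A family of kind (2) has the entry $(M\vee P)^\circ$ on one edge and $M^\circ$ on the others. All its entries annihilate $K_{\mathsf m}$, which covers the matched outputs. The first entry annihilates $K_{\mathsf p}$, which covers the unmatched output.
\end{proof}

The following lemma is the only place where soundness deteriorates. In $\Rel$, one would prove it by asking for each history on which side of a partition it lies.

\begin{lemma}\label{lem:double}
The double dual of a $j$-sound triple is $(j+1)$-sound.
\end{lemma}
\begin{proof}
Let $(M,N,P)$ be $j$-sound. By Lemma \ref{lem:ann}, its double dual is
\[\big(M^{\circ\circ},\ N^{\circ\circ},\ N^{\circ\circ}\wedge(M^{\circ\circ}\vee P^{\circ\circ})\big).\]
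By Lemma \ref{lem:null}, the triple $(M^{\circ\circ},N^{\circ\circ},P^{\circ\circ})$ is $j$-sound. We rename it $(M,N,P)$. By the modular law (\ref{eq:modular}), the double dual is then
\[\big(M,\ N,\ P\vee(M\wedge N)\big).\]
Condition (1) is unchanged. For condition (2), consider a family with the entry $P\vee(M\wedge N)$ on $j+1$ edges and $N$ on the others, and expand the suprema. All entries of all terms lie below $N$. A term in which $M\wedge N$ occurs at least twice vanishes by (1). In any other term, $P$ occurs at least $j$ times, so it vanishes by (2).
\end{proof}

\subsection{Maximal matchings}

\begin{proposition}\label{prop:matching}
Let $G$ be a $d$-regular bipartite graph of girth greater than $2L+2$. If a protocol of length $L$ computes a maximal matching of every subforest of $G$ with probability one, then $L\geq d$.
\end{proposition}
\begin{proof}
We claim that for each $t=L,\ldots,1$ there is a triple at time $t$, on the class that receives at step $t$, which is $j$-sound and has a $j'$-sound dual, where $j+j'=L-t+2$. For $t=L$ this is Lemma \ref{lem:start}.

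Let $(M,N,P)$ be such a triple at time $t$. By Theorem \ref{thm:elim}(a), the triple $(M^\dn,N^\dn,P^\dn)$ at time $t-1$ is $j$-sound. Since $M^\dn\vee P^\dn=(M\vee P)^\dn$, its dual is $j'$-sound by Theorem \ref{thm:elim}(b). If $t>1$, this dual lives on the class that receives at step $t-1$, and its own dual is $(j+1)$-sound by Lemma \ref{lem:double}. This proves the claim.

For $t=1$, the same argument yields a $j$-sound triple at time $0$ with a $j'$-sound dual, where $j+j'=L+1$. We again call it $(M,N,P)$. At time $0$ all reachable states equal $\CC$, and no effect $\Theta^0_{z,A}$ vanishes on $(\CC)_{e\in A}$. Hence:
\begin{itemize}
\item each vertex in the class of the triple has at most one edge with $M(e)=\CC$, since otherwise two such edges form a set $A$ violating (1);
\item each vertex in this class has at most $j-1$ edges with $P(e)=\CC$, since otherwise $j$ such edges form a set $A$ violating (2);
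\item likewise, each vertex in the other class has at most $j'-1$ edges with $(M\vee P)^\circ(e)=\CC$.
\end{itemize}
Every edge is of at least one of these three types. If each class has $\nu$ vertices, we obtain $d\nu\leq\nu+(j-1)\nu+(j'-1)\nu=L\nu$.
\end{proof}

\begin{theorem}\label{thm:matching}
Let $T\geq1$, $\Delta\geq T+2$ and $n\geq8(T+2)^{2T+6}$. No exact quantum algorithm finds a maximal matching in $T$ rounds on all properly $2$-coloured forests with $n$ vertices and maximum degree at most $\Delta$.
\end{theorem}
\begin{proof}
Let $G$ be given by Lemma \ref{lem:girth} for $d=T+2$ and $g=2T+5$. Give its vertices distinct identifiers, and order its edges. Each subforest becomes a valid input if we number the ports according to this order and add isolated vertices. So by Lemma \ref{lem:normal}, such an algorithm yields a protocol of length $T+1<d$, contradicting Proposition \ref{prop:matching}.
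\end{proof}

In particular, $\Delta-1$ rounds are necessary when $\Delta\geq3$ and $n\geq8\Delta^{2\Delta+2}$.

\begin{corollary}\label{cor:mis}
Let $T\geq0$, $\Delta\geq4T+4$ and $n\geq8(2T+3)^{4T+8}$. No exact quantum algorithm finds a maximal independent set in $T$ rounds on all graphs with $n$ vertices and maximum degree at most $\Delta$.
\end{corollary}
\begin{proof}
Let $G$ be given by Lemma \ref{lem:girth} for $d=2T+3$ and $g=4T+7$, and give its edges distinct identifiers in $\{1,\ldots,n\}$. The line graph of a subforest $F$ has maximum degree at most $2d-2\leq\Delta$, and its maximal independent sets are the maximal matchings of $F$.

Suppose that an algorithm as in the statement exists. We run it on the line graph, padded with isolated vertices, by letting each white vertex simulate its edges. In a first round, each black vertex tells its neighbours which edges it has in $F$. After that, each round on the line graph takes two rounds on $F$. Lemma \ref{lem:normal} yields a protocol of length $2T+2<d$, contradicting Proposition \ref{prop:matching}.
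\end{proof}

\begin{corollary}
Exact quantum algorithms for maximal matching and for maximal independent set need $\Omega(\min\{\Delta,\log n/\log\log n\})$ rounds.
\end{corollary}
\begin{proof}
In both preceding statements, the conditions are $\Delta\geq O(T)$ and $\log n\geq O(T\log T)$, for suitable absolute constants.
\end{proof}

\subsection{Sinkless orientations}

A \emph{sinkless orientation} is an orientation in which every vertex of degree at least three has an outgoing edge. It can be found deterministically in $O(\log n)$ rounds \cite{GS,simple}, so the next bound is optimal. The final count is the one used in \cite{simple}.

\begin{theorem}\label{thm:sinkless}
Let $T\geq1$ and $n\geq8\cdot5^{2T+6}$. No exact quantum algorithm finds a sinkless orientation in $T$ rounds on all properly $2$-coloured forests with $n$ vertices and maximum degree at most $5$.
\end{theorem}
\begin{proof}
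Suppose otherwise. As before, we obtain a protocol of length $L=T+1$ on a $5$-regular bipartite graph $G$ of girth greater than $2L+2$. The labels are $\mathsf{in}$ and $\mathsf{out}$, as seen from the white endpoint. For $|A|\geq3$, the permitted outputs are those containing $\mathsf{out}$.

Call a family of reachable states $K(e)$ on a colour class \emph{sound} if $\Theta^t_{z,A}$ vanishes on $(K(e))_{e\in A}$ whenever $z$ is in that class and $|A|=3$. By Proposition \ref{prop:last}, both $K_{\mathsf{out}}$ and $K_{\mathsf{out}}^\circ$ are sound at time $L$. Suppose that $K$ and $K^\circ$ are sound at time $t\geq 1$, with $K$ on the receiving class. By Theorem \ref{thm:elim} and Lemma \ref{lem:null}, the families $K':=(K^\dn)^\circ$ and $(K')^\circ$ are sound at time $t-1$, and $K'$ lives on the other class.

Hence there are sound families $K$ and $K^\circ$ at time $0$. On each edge, one of them equals $\CC$, and we assign the edge to the corresponding endpoint. By soundness, each vertex is assigned at most two edges. This is impossible, since $G$ has $5/2$ times as many edges as vertices.
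\end{proof}

\section{Exact colourings}\label{sec:upper}

We now show that exact algorithms can break symmetry in one round. The shape of the algorithm is that of \cite{GL,FLS}: neighbours share maximally entangled states, and each measurement operator is supported on a space of maps from a subspace into its orthogonal complement. The difficulty is to make these operators sum to the identity exactly. We achieve this by giving different identifiers inequivalent representations of a group with property (T). Pairwise separated families of this kind are familiar from the theory of quantum expanders \cite{Pisier}.

All spaces of linear maps carry the Hilbert--Schmidt inner product. We write $\ssl_m$ for the space of traceless $m\times m$ matrices, and $\mathcal N_m\subseteq\ssl_m$ for the set of matrices $\phi\psi^*$ with $\phi,\psi$ orthonormal.

\subsection{Nilpotent matrices}

\begin{lemma}\label{lem:nil}
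For $m\geq2$ there are a finite set $\mathcal G_m\subseteq\mathcal N_m$ and a number $\delta_m>0$ with the following properties.
\begin{itemize}
\item[(a)] The identity on $\ssl_m$ equals $\sum_{g\in\mathcal G_m}\beta_g\proj g$ for some $\beta_g>0$.
\item[(b)] For each Hilbert space $K$ and each selfadjoint $X$ on $\ssl_m\otimes K$ with $\|X\|\leq\delta_m$, there are positive operators $X_g$ on $K$ such that $1+X=\sum_{g\in\mathcal G_m}\proj g\otimes X_g$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $B$ be an operator on $\ssl_m$ such that $\langle g,Bg\rangle=0$ for all $g\in\mathcal N_m$. Each conjugate of the matrix unit $e_{12}$ is a multiple of an element of $\mathcal N_m$. So the function
\[(s,t)\mapsto\langle se_{12}s^{-1},\,B(te_{12}t^{-1})\rangle\]
on $GL_m\times GL_m$ vanishes on the diagonal. It is antiholomorphic in $s$ and holomorphic in $t$, hence it vanishes identically. Since the conjugates of $e_{12}$ span $\ssl_m$, we get $B=0$. Thus the projections $\proj g$ span all operators on $\ssl_m$.

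The set $\mathcal N_m$ is an orbit of the unitary group, which acts irreducibly on $\ssl_m$. By Schur's lemma, the average of $\proj g$ over this orbit is a positive multiple of the identity. So every nonzero selfadjoint $B$ with $\langle g,Bg\rangle\geq0$ for all $g\in\mathcal N_m$ has positive trace. This means that the identity is an interior point of the convex cone generated by the $\proj g$. Choose finitely many of these projections that span. After subtracting a small multiple of their sum from the identity, we are still in the cone. This proves (a) for a set $\mathcal G_m$ whose projections span.

Choose selfadjoint $B_g$ such that $Y=\sum_g\mathrm{Tr}(B_gY)\proj g$ for all operators $Y$ on $\ssl_m$. Let $X_g=\beta_g+(\mathrm{Tr}(B_g\,\cdot)\otimes\id)(X)$. The second summand is selfadjoint and has norm at most $\|B_g\|_1\|X\|$. Hence (b) holds for any $\delta_m>0$ with $\delta_m\|B_g\|_1\leq\beta_g$ for all $g$.
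\end{proof}

\subsection{Separated representations}

The group $\Gamma=SL_3(\mathbb Z)$ has property (T) \cite{BHV}. So for a generating set $\gamma_1=1,\gamma_2,\ldots,\gamma_r$ there is a $\kappa\in(0,2)$ such that $\max_i\|\gamma_if-f\|\geq\kappa\|f\|$ for all vectors $f$ in any unitary representation without nonzero invariant vectors. Since $\Gamma$ is infinite and residually finite, it has pairwise inequivalent irreducible unitary representations $\pi_u$ on finite-dimensional spaces $K_u$, indexed by $u\in\mathbb N$.

Let $J_u=\CC^r\otimes K_u$, and let $D_u=\sum_ie_{ii}\otimes\pi_u(\gamma_i)$, which is a unitary on $J_u$. For $u\neq v$, let $\Pi_0$ and $\Pi_1$ be the projections of $\Hom(J_u,J_v)$ onto the subspaces
\[1\otimes\Hom(K_u,K_v)\qquad\text{and}\qquad D_v\big(1\otimes\Hom(K_u,K_v)\big)D_u^*.\]

\begin{lemma}\label{lem:gap}
There is a $\lambda<1$, independent of $u$ and $v$, such that $S:=\frac12(\Pi_0+\Pi_1)$ satisfies $\|S\|\leq\lambda$.
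\end{lemma}
\begin{proof}
By Schur's lemma, the representation $\gamma f=\pi_v(\gamma)f\pi_u(\gamma)^*$ on $\Hom(K_u,K_v)$ has no nonzero invariant vectors. By the parallelogram law, for each $f$ there is an $i\neq1$ with $\|f+\gamma_if\|\leq\sqrt{4-\kappa^2}\,\|f\|$. So $\frac1r\sum_i\gamma_i$ has norm at most $\lambda_0:=(r-2+\sqrt{4-\kappa^2})/r<1$. Since
\[\tfrac1r\big\langle1\otimes f',\,D_v(1\otimes f)D_u^*\big\rangle=\Big\langle f',\tfrac1r\sum_i\gamma_if\Big\rangle,\]
we have $\|\Pi_0\Pi_1\|\leq\lambda_0$. Hence $\|S\|\leq\frac12(1+\lambda_0)$.
\end{proof}

\subsection{The algorithm}

\begin{proposition}\label{prop:povm}
There are a finite set $\mathcal C$, Hilbert spaces $H_u$, and projections $E_u^c$ on $H_u$, for $u\in\mathbb N$ and $c\in\mathcal C$, with the following property. For $u\neq v$, the identity on $\Hom(H_u,H_v)$ is a sum $\sum_{c\in\mathcal C}F_c$ of positive operators, where $F_c$ is supported on the space of all $x$ such that $x=(1-E_v^c)xE_u^c$.
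\end{proposition}
\begin{proof}
Choose $k$ such that $(1+(1-\lambda)^{-2})\lambda^k\leq\delta_{r^2}$, and let $H_u=J_u^{\otimes(k+2)}$. The space $J_u$ has two factorizations as $\CC^r\otimes K_u$: the given one, with index $0$, and its image under $D_u$, with index $1$.

A \emph{frame} $\alpha$ is either a choice of indices $i,j$ for the first two copies of $J_u$, or a choice of one later copy and an index $i$ for it. A frame gives factorizations $H_u\cong\CC^m\otimes K_u^\alpha$ for all $u$, where $m=r^2$ in the first case and $m=r$ in the second. So it identifies $\Hom(H_u,H_v)$ with $M_m(\CC)\otimes\Hom(K_u^\alpha,K_v^\alpha)$. The projection $\Pi_\alpha$ onto $1\otimes\Hom(K_u^\alpha,K_v^\alpha)$ is $\Pi_i\otimes\Pi_j\otimes1$ in the first case. In the second case, it is $\Pi_i$ acting on the chosen copy.

Let $\mathcal C$ consist of the pairs $c=(\alpha,g)$ with $g=\phi\psi^*\in\mathcal G_m$, and let $E_u^c=\psi\psi^*\otimes1$ in the frame $\alpha$. Each $x\in g\otimes\Hom(K_u^\alpha,K_v^\alpha)$ satisfies $x=(1-E_v^c)xE_u^c$. Let $\mathcal K$ be the convex cone generated by the positive operators that are supported on one of these subspaces. It suffices to show that $1\in\mathcal K$.

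Let $Q=S^{\otimes k}$, acting on the last $k$ copies. We have
\[1-Q=\sum_{l=1}^kS^{\otimes(l-1)}\otimes(1-S)\otimes1,\qquad1-S=\tfrac12\sum_i(1-\Pi_i).\]
So $S\otimes S\otimes(1-Q)$ is a sum of operators $1-\Pi_i$ on a single later copy, tensored with positive operators on the other copies. By Lemma \ref{lem:nil}(a), it lies in $\mathcal K$.

Let $X_{ij}$ be the selfadjoint part of
\[(1-\Pi_i)(1-S)^{-1}\otimes(1-S)^{-1}(1-\Pi_j).\]
Then $\frac14\sum_{i,j}X_{ij}=1$ and $\|X_{ij}\|\leq(1-\lambda)^{-2}$. Moreover, $\Pi_i\otimes\Pi_j$ annihilates $X_{ij}$ from both sides. Hence
\[Y_{ij}:=\big(X_{ij}-(1-\Pi_i\otimes\Pi_j)\big)\otimes Q\]
is selfadjoint, has norm at most $\delta_{r^2}$, and is supported on the range of $(1-\Pi_i\otimes\Pi_j)\otimes1$. By Lemma \ref{lem:nil}(b), we have $(1-\Pi_i\otimes\Pi_j)\otimes1+Y_{ij}\in\mathcal K$. Finally,
\[1=S\otimes S\otimes(1-Q)+\tfrac14\sum_{i,j}\big((1-\Pi_i\otimes\Pi_j)\otimes1+Y_{ij}\big).\qedhere\]
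\end{proof}

\begin{theorem}\label{thm:colour}
There is an absolute constant $q$ and an exact one-round quantum algorithm that properly $q$-colours every directed graph in which all in-degrees and out-degrees are at most one.
\end{theorem}
\begin{proof}
We identify vertices with their identifiers. Each vertex $v$ prepares a maximally entangled state $\Phi_v\in H_v\otimes\overline{H_v}$. It sends $\overline{H_v}$ and its identifier to its successor, if it has one. A vertex without a predecessor outputs an extra colour, and no two such vertices are adjacent. A vertex $v$ with predecessor $u$ holds $\overline{H_u}\otimes H_v\cong\Hom(H_u,H_v)$. It performs the measurement $(F_c)_c$ of Proposition \ref{prop:povm} and outputs the result.

The operator $F_c$ is supported on the range of $\overline{E_u^c}\otimes(1-E_v^c)$. So the operator for the event that $v$ and its successor both output $c$ is dominated by the projection $(1-E_v^c)\otimes\overline{E_v^c}$ on $H_v\otimes\overline{H_v}$. This projection annihilates $\Phi_v$.
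\end{proof}

\begin{corollary}
Exact quantum algorithms find a maximal matching and a maximal independent set in $O(\Delta)$ rounds, independently of $n$. Hence both problems have exact quantum complexity $\Theta(\Delta)$ for all $n$ that are large enough in terms of $\Delta$.
\end{corollary}
\begin{proof}
In one round, the vertices exchange identifiers and port numbers. Direct each edge towards its larger identifier, and classify the edges by the ports at their tail and head. In each of the $\Delta^2$ classes, all in-degrees and out-degrees are at most one. Applying Theorem \ref{thm:colour} to all classes in parallel gives a proper colouring with $q^{\Delta^2}$ colours.

The algorithms of \cite{PR,BEK} use identifiers only as an initial proper colouring, and take $O(\Delta+\log^*C)$ rounds if it has $C$ colours. This gives the upper bounds. The lower bounds are Theorem \ref{thm:matching} and Corollary \ref{cor:mis}.
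\end{proof}

\section{Conclusions and future work}

We have carried out round elimination for exact quantum algorithms by working with effects in $\FdOS$. For maximal matchings and maximal independent sets, such algorithms save the term $\log^*n$ of the classical complexity, but no more than a constant factor of the term $\Delta$. For sinkless orientations on graphs of bounded degree, they save no more than a constant factor.

The problem of \cite{FLS} remains open for algorithms that may fail with small probability. Their dimensions may grow as the failure probability decreases, so a limiting argument leads to infinite-dimensional Hilbert spaces. The closed subspaces of such a space form a lattice that is orthomodular but not modular, and our proof of Lemma \ref{lem:double} does not apply to it. It would be interesting to know whether this failure can be turned into a faster algorithm. We would also like to know which other classical proofs by round elimination need only the modular law.

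\end{document}
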